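\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dtv}{d_{\mathrm{tv}}}
\newcommand{\adv}{\mathrm{adv}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\restate}[2]{\medskip\noindent\textbf{Theorem~\ref{#1}.} \emph{#2}\medskip}

\title{The Threshold for Sampling Fractional Colourings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $b$-fold $q$-colouring gives each vertex of a graph $b$ out of $q$ colours, with disjoint sets on adjacent vertices. We locate the computational threshold of this model on graphs of maximum degree $\Delta\geq3$, for every $b$. If $q>b\Delta$, the colourings can be sampled in polynomial time and counted by a fully polynomial randomised approximation scheme (FPRAS). If $2b<q<b\Delta$, there is no FPRAS unless $\mathbf{NP}=\mathbf{RP}$. For $b\geq2$ the algorithm works with fewer colours than greedy colouring needs. We also prove strong spatial mixing for $q>b\Delta$. On the triangular lattice it holds exactly when $q\geq6b+1$. The algorithm builds on Mizgerd's recent inequality for 3-colourings, and the hardness proof combines a first-moment argument with H{\aa}stad's theorem on linear equations. No computer assistance is needed.
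\end{abstract}

\section{Introduction}

A \emph{$b$-fold $q$-colouring} of a graph $G$ assigns a $b$-element subset of $\{1,\dots,q\}$ to every vertex so that the two ends of each edge have no colour in common. These are the objects that define the fractional chromatic number, and they are the homomorphisms from $G$ to a Kneser graph. The case $b=1$ is proper colouring. On the triangular lattice they model the allocation of radio channels to a network of hexagonal cells~\cite{MR}. We ask for which values of $q$ such colourings can be sampled almost uniformly, and approximately counted, in polynomial time.

The model sits between two familiar spin systems. For $b=1$ it is the zero-temperature anti-ferromagnetic Potts model. In general it consists of $q$ independent copies of the hard-core lattice gas, one for each colour, conditioned so that every vertex is occupied in exactly $b$ copies. Each copy then has density $b/q$. Proper colourings change from tractable to intractable at $q=\Delta$, where $\Delta$ is the maximum degree~\cite{Miz,GSV,GGHSV}. The hard-core model does so at its uniqueness threshold on the $\Delta$-regular tree~\cite{Weitz,Sly}, where the density on the tree is $1/\Delta$. We show that $b/q=1/\Delta$ is the threshold for the whole family.

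This is not what the theory of proper colourings gives. Replace each vertex of $G$ by a clique on $b$ vertices, and join the cliques of adjacent vertices completely. Up to the ordering inside the cliques, the proper $q$-colourings of this graph $G[K_b]$ are the $b$-fold $q$-colourings of $G$. Its maximum degree is $b(\Delta+1)-1$, so even the best possible theorem in terms of maximum degree stops at about $b(\Delta+1)$ colours. Below $b(\Delta+1)$ colours, a colouring of the neighbours of a vertex need not extend to that vertex. Our algorithm works all the way down to $b\Delta+1$. For cubic $G$ and large $b$, it samples proper colourings of $G[K_b]$ with about three quarters as many colours as the maximum degree.

The sampler is the \emph{Kempe dynamics}, which exchanges two colours on connected sets of vertices. We analyse it three colours at a time. A vertex holding two of the three colours is described by the colour it lacks, and every neighbour holding one of the three must hold that very colour. Contracting these forced equalities leaves an ordinary 3-colouring problem. When the contributions of all triples are added, the $b$ colours on a vertex cost that vertex nothing, and only the $b\Delta$ colours on its neighbours count.

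\subsection{Organisation}

Section~\ref{sec:prelim} contains the definitions. In Section~\ref{sec:results} we state the theorems and compare them with earlier work. Section~\ref{sec:loose} provides two recolouring lemmas, and Section~\ref{sec:gap} proves the spectral gap. Strong spatial mixing is derived in Section~\ref{sec:decay}, and the algorithms in Section~\ref{sec:mixing}. The hardness proof in Section~\ref{sec:hard} can be read independently of Sections~\ref{sec:loose}--\ref{sec:mixing}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Basic notation}

Fix integers $b\geq1$, $\Delta\geq3$ and $q>2b$. Let $[q]=\{1,\dots,q\}$ and $M=\binom qb$. A \emph{$b$-set} is a $b$-element subset of $[q]$. Throughout, $G$ is a finite or infinite simple graph of maximum degree at most $\Delta$. Logarithms are natural.

A \emph{region} is a finite set $R$ of vertices, and $\partial R$ is the set of vertices outside $R$ with a neighbour in $R$. Once $R$ is chosen, we ignore all edges with no end in $R$. A \emph{boundary colouring} $\calB$ gives each vertex of $\partial R$ either a $b$-set or the empty set.

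An \emph{instance} consists of a region $R$, a boundary colouring $\calB$ and a \emph{demand} $b_v\in\{1,\dots,b\}$ for each $v\in R$. A \emph{colouring} of the instance is a map $\sigma$ from $R\cup\partial R$ to subsets of $[q]$ such that
\begin{itemize}
\setlength{\itemsep}{0pt}
\item $\sigma=\calB$ on $\partial R$, and $|\sigma(v)|=b_v$ for $v\in R$, and
\item $\sigma(u)\cap\sigma(v)=\emptyset$ for every edge $uv$.
\end{itemize}
The set of colourings is $\Omega$. If it is non-empty, the instance is \emph{feasible}, and $\pi$ or $\pi_\calB$ denotes the uniform distribution on $\Omega$. Norms and inner products of functions on $\Omega$ are those of $L^2(\pi)$. An instance is \emph{full} if every demand is $b$. Taking $R$ to be all of a finite graph gives its $b$-fold $q$-colourings.

A vertex is \emph{coloured} if it lies in $R$ or receives a non-empty set from $\calB$. A vertex of $R$ is \emph{loose} if it has at most $\Delta-1$ coloured neighbours. An instance is \emph{loose} if every component of $G[R]$ contains a loose vertex. Examples are a connected finite graph that is not $\Delta$-regular, and a region of a lattice with empty boundary colouring.

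\subsection{Strong spatial mixing}

For $w\in\partial R$ and $R'\subseteq R$, let $d_R(w,R')$ be the length of a shortest path from $w$ to $R'$ whose other vertices lie in $R$. Write $\pi_\calB(R')$ for the marginal on $R'$, and $\dtv$ for total variation distance. There is \emph{strong spatial mixing} on $G$ if there are $C,c>0$ such that
\[
\dtv\bigl(\pi_\calB(R'),\pi_{\calB'}(R')\bigr)\leq C|R'|\,e^{-c\,d_R(w,R')}
\]
for all $R$, $R'$ and $w$, and all pairs of feasible full instances on $R$ whose boundary colourings $\calB,\calB'$ differ only at $w$. This is the single-discrepancy definition used in~\cite{GMP,Jal}.

\subsection{The Kempe dynamics}

Let $\alpha$ be a pair of colours. A vertex $v\in R\cup\partial R$ is \emph{$\alpha$-split} if $|\sigma(v)\cap\alpha|=1$. An \emph{$\alpha$-chain} is a component of the subgraph induced by the $\alpha$-split vertices. To \emph{flip} a chain is to exchange the two colours of $\alpha$ on all its vertices. A vertex outside a chain but adjacent to it holds neither colour of $\alpha$. Hence flipping a chain contained in $R$ gives another colouring, with the same $\alpha$-chains.

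One step of the \emph{Kempe dynamics} is as follows.
\begin{enumerate}
\setlength{\itemsep}{0pt}
\item Choose a pair $\alpha$ uniformly at random.
\item Flip each $\alpha$-chain contained in $R$ independently with probability $1/2$.
\end{enumerate}
For $b=1$ this is the algorithm of Wang, Swendsen and Koteck\'y~\cite{WSK}. The \emph{mixing time} $\tau(\delta)$ is the least number of steps after which, from every starting colouring, the distribution is within $\delta$ of $\pi$ in total variation.

\subsection{Approximate counting}

An FPRAS for $|\Omega|$ takes an instance and $\epsilon\in(0,1)$. In time polynomial in $|R|$ and $1/\epsilon$, it returns a number that lies in $[e^{-\epsilon}|\Omega|,e^{\epsilon}|\Omega|]$ with probability at least $3/4$. Taking the median of independent runs makes the failure probability exponentially small~\cite{JVV}.

\section{Our results and related work}
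\label{sec:results}

The first two theorems locate the threshold.

\newcommand{\thmfpras}{If $q>b\Delta$, then there is an FPRAS for the number of $b$-fold $q$-colourings of a graph of maximum degree at most $\Delta$. When a colouring exists, one can be sampled almost uniformly in polynomial time. Both statements hold for every full instance, with any boundary colouring.}
\begin{theorem}\label{thm:fpras}\thmfpras\end{theorem}

\newcommand{\thmhard}{If $2b<q<b\Delta$, then there is $c>0$ with the following property. Unless $\mathbf{NP}=\mathbf{RP}$, no randomised polynomial-time algorithm approximates the number of $b$-fold $q$-colourings within a factor $e^{cn}$ on $n$-vertex graphs of maximum degree at most $\Delta$. This holds even for triangle-free graphs that have such a colouring.}
\begin{theorem}\label{thm:hard}\thmhard\end{theorem}

The condition $q>2b$ only excludes trivial cases. If $q<2b$, no edge can be coloured. If $q=2b$, one vertex determines the colouring of its component.

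The next two theorems describe mixing in space and in time.

\newcommand{\thmssm}{If $q>b\Delta$, then there is strong spatial mixing on every graph of maximum degree at most $\Delta$. On the triangular lattice, with $q\geq3b$, there is strong spatial mixing if and only if $q\geq6b+1$.}
\begin{theorem}\label{thm:ssm}\thmssm\end{theorem}

\newcommand{\thmmix}{If $q>b\Delta$, then the Kempe dynamics on a loose instance with $|R|=n$ has mixing time $\tau(\delta)\leq\bigl\lceil\frac{q^2}{q-b\Delta}\bigl(bn\log q+\log\frac1\delta\bigr)\bigr\rceil$.}
\begin{theorem}\label{thm:mix}\thmmix\end{theorem}

The earlier work closest to ours concerns $b=1$. On the triangular lattice, mixing was proved for 11 colours by Salas and Sokal~\cite{SS}, for 10 colours by Goldberg, Martin and Paterson~\cite{GMP}, and for 9 colours by Jalsenius~\cite{Jal}, each time with a computer. Theorem~\ref{thm:ssm} includes the statement that 7 is the least possible number for strong spatial mixing in the sense of~\cite{GMP,Jal}.

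For general graphs, Jerrum~\cite{Jer} proved rapid mixing for $q>2\Delta$ and Vigoda~\cite{Vig} for $q>11\Delta/6$. For large $\Delta$, Carlson and Vigoda~\cite{CV} reached $1.809\Delta$, and Boban et al.~\cite{Boban} recently reached $(1+o(1))\Delta$. Mizgerd~\cite{Miz} proved that the Glauber dynamics mixes rapidly whenever $q\geq\Delta+2$, and he reports an independent proof by Shi and Shao. Applied to $G[K_b]$, this gives an FPRAS for $q\geq b(\Delta+1)+1$, which is the best previous bound we know for $b$-fold colourings.

Our positive results depend on Mizgerd's weighted three-colour inequality, quoted as Lemma~\ref{lem:miz}. We also use his operator and his way of summing over triples of colours. For $b=1$, Lemma~\ref{lem:gap} is his calculation. The main new step is the contraction in Lemma~\ref{lem:triple}, which removes a vertex's own demand from the bound.

On the hardness side, Galanis, \v{S}tefankovi\v{c} and Vigoda~\cite{GSV} treated $b=1$ with even $q<\Delta$. Galanis, Guo, He, \v{S}tefankovi\v{c} and Vigoda~\cite{GGHSV} extended this to all $3\leq q<\Delta$, even on bipartite graphs. We know the latter work through its description in~\cite{Boban}. The general hardness theorem of~\cite{GSV} assumes an interaction matrix with only one positive eigenvalue, which fails for Kneser graphs when $b\geq2$. We take random bipartite gadgets from~\cite{Sly,GSV}, and the description of their first moment by matrix norms from~\cite{GSV}. Our reduction needs neither a second moment nor a classification of the phases.

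Two questions are not settled here. The first is the complexity at the single value $q=b\Delta$. The second is uniqueness of the Gibbs distribution on graphs of exponential growth, which for $b=1$ goes back to Brightwell and Winkler~\cite{BW}. We obtain uniqueness only under subexponential growth (Corollary~\ref{cor:unique}).

\section{Loose vertices and long paths}
\label{sec:loose}

From here to the end of Section~\ref{sec:mixing} we assume that $q>b\Delta$.

A loose vertex and its neighbours hold at most $b\Delta$ colours. So in every colouring there is a \emph{spare} colour for it, meaning one that none of them holds. To \emph{reduce} a loose instance at a loose vertex $v$, we lower $b_v$ by one. If it becomes zero, we remove $v$ from $R$ and give it the empty set. The reduced instance is again loose, because removing $v$ makes all its neighbours in $R$ loose.

A \emph{single move} replaces one colour at one vertex of $R$ by a colour held by neither that vertex nor its neighbours. It is the flip of a one-vertex chain. The next lemma is the usual degeneracy argument, as in~\cite{DFFV}.

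\begin{lemma}\label{lem:connected}
A loose instance is feasible, and a colouring can be found in polynomial time. Any two of its colourings are joined by a sequence of single moves.
\end{lemma}

\begin{proof}
We use induction on the total demand. Reduce the instance at a loose vertex $v$. Any colouring of the reduced instance extends by giving $v$ a spare colour, which proves the first statement.

Given colourings $\sigma$ and $\sigma'$, call one colour of $v$ the \emph{token} in each. Without the tokens, they are joined by single moves of the reduced instance. We perform these moves starting from $\sigma$. The token obstructs a move only if the move brings the token's colour to $v$ or to a neighbour of $v$. In that case we first change the token to a spare colour. At the end, at most one more move gives the token its colour in $\sigma'$.
\end{proof}

Where there is no loose vertex, a path serves instead. A list-colouring lemma of this kind appears in work of Aubry, Godin and Togni~\cite{AGT}. We include a proof.

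\begin{lemma}\label{lem:path}
Let $v_1,\dots,v_{2b}$ be an induced path in $G$, and give every other vertex an arbitrary set of at most $b$ colours. Then the vertices of the path can be given $b$-sets so that every edge meeting the path has disjoint sets at its ends.
\end{lemma}

\begin{proof}
Let $A_i$ be the set of colours not held by any neighbour of $v_i$ off the path. Then $|A_i|\geq b+1$ at the two ends, and $|A_i|\geq2b+1$ otherwise.

Call a pair $(X,k)$, with $X\subseteq[q]$ and $k\leq b$, \emph{good at $i$} if the following holds. For every $b$-set $S$ with $|S\cap X|\leq k$, the vertices $v_1,\dots,v_i$ can be coloured from $A_1,\dots,A_i$, with disjoint sets on consecutive vertices, so that $v_i$ avoids $S$. If $X\subseteq A_1$ has size $b+1$, then $(X,1)$ is good at $1$.

Suppose that $(X,k)$ is good at $i$, where $|X|\in\{b,b+1\}$ and $i+1<2b$. Choose $Y\subseteq A_{i+1}\setminus X$ of size $2b+1-|X|$. We claim that $(Y,|Y|-b+k)$ is good at $i+1$. Indeed, if $|S\cap Y|\leq|Y|-b+k$, we can take $b-k$ colours from $Y\setminus S$ and complete them to a $b$-set inside $A_{i+1}\setminus S$. This set has at most $k$ colours in $X$, so it can be used on $v_{i+1}$.

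Thus $(|X|,k)$ changes from $(b+1,k)$ to $(b,k)$ and then to $(b+1,k+1)$. At $i=2b-1$ we reach $k=b$, and any $b$-set in $A_{2b}$ can be used on $v_{2b}$.
\end{proof}

\section{Three colours at a time}
\label{sec:gap}

\subsection{Free trees}

Fix a feasible instance. An $\alpha$-chain is a \emph{free tree} if it is contained in $R$ and induces a tree. The colourings reachable from a given one by flipping free trees of $\alpha$ form a Boolean cube, and these cubes partition $\Omega$. On each cube, a function $f$ has a Fourier expansion
\[
f=\sum_{\calF}\hat f_\alpha(\calF)\chi_\calF .
\]
Here $\calF$ runs over sets of free trees, and $\chi_\calF$ is the product of the signs that record their orientations. For $\calF\neq\emptyset$, let $T_\calF$ be a member of $\calF$ with the fewest vertices, with ties broken by a fixed order on vertex sets. Following~\cite{Miz}, define
\[
L_\alpha f=\sum_{\calF\neq\emptyset}\frac{\hat f_\alpha(\calF)}{|T_\calF|}\chi_\calF,
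\qquad L=\sum_\alpha L_\alpha .
\]
Each $L_\alpha$ is self-adjoint and positive semidefinite. If $h(T)$ is a number that depends on a cube and a free tree $T$ of that cube, write
\[
\calE_\alpha[h]=\E\sum_{\calF\neq\emptyset}h(T_\calF)\frac{\hat f_\alpha(\calF)^2}{|T_\calF|^2},
\]
where the expectation is over the cube of a random colouring. By Parseval's identity,
\begin{equation}\label{eq:parseval}
\|L_\alpha f\|^2=\calE_\alpha[1],\qquad\langle f,L_\alpha f\rangle=\calE_\alpha[\,|T|\,].
\end{equation}

We also need these notions for ordinary 3-colourings. Let $H$ be a finite, loopless, 3-colourable multigraph. Give its vertices positive masses, and mark some of them. In a proper 3-colouring of $H$, a free tree is a two-coloured component that is a tree and has no marked vertex. Two parallel edges count as a cycle. Let $m(T)$ be the total mass of $T$, and let $\partial_HT$ be the set of edges leaving $T$. Define $L^H_\alpha$ as above, except that $T_\calF$ is a member of least mass and the divisor is $m(T_\calF)$.

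\begin{lemma}[Proposition~2.4 of Mizgerd~\cite{Miz}]\label{lem:miz}
For every real function $f$ on the proper 3-colourings of $H$, under the uniform distribution,
\[
\E\Bigl(\sum_\alpha L^H_\alpha f\Bigr)^2\geq
\E\sum_\alpha\sum_{\calF\neq\emptyset}
\frac{|T_\calF|+2-|\partial_HT_\calF|}{2\,m(T_\calF)^2}\,\hat f_\alpha(\calF)^2 .
\]
\end{lemma}

In~\cite{Miz} the expansion uses the signs of all two-coloured components. Summing out those that are not free trees, by Parseval's identity, gives the form above. Ties are broken there so as to maximise the right-hand side, so the inequality holds for any tie-breaking rule. It also holds conditionally on the colours of any set of marked vertices. To see this, multiply $f$ by the indicator of the condition, which is constant on every cube.

\subsection{Contracting the forced equalities}

We return to our instance. For a free tree $T$ of $\alpha$ and a colour $i\notin\alpha$, let $n_i(T)$ be the number of ordered pairs $(u,w)$ of adjacent vertices with $u\in T$ and $i\in\sigma(w)$. The vertex $w$ may lie in $T$. This number is constant on the cube.

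\begin{lemma}\label{lem:triple}
Let $\Gamma$ be a set of three colours. For a pair $\alpha\subset\Gamma$, let $i(\alpha)$ be the third colour. Then, for every $f\colon\Omega\to\mathbb R$,
\[
\Bigl\|\sum_{\alpha\subset\Gamma}L_\alpha f\Bigr\|^2\geq
\frac12\sum_{\alpha\subset\Gamma}\calE_\alpha\bigl[\,|T|+2-n_{i(\alpha)}(T)\bigr].
\]
\end{lemma}

\begin{proof}
Condition on the sets $\sigma(v)\setminus\Gamma$. Flips within $\Gamma$ preserve them, so it suffices to prove the conditional inequality. The numbers $k_v=|\sigma(v)\cap\Gamma|$ are now fixed, and $k_u+k_v\leq3$ on every edge. A vertex with $k_v\in\{0,3\}$ has no choice left and places no further constraint on its neighbours, so we discard it.

Give each remaining vertex a \emph{spin} in $\Gamma$. If $k_v=1$, the spin is the colour of $\Gamma$ that $v$ holds. If $k_v=2$, it is the colour of $\Gamma$ that $v$ lacks. There are two kinds of edges.
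\begin{itemize}
\setlength{\itemsep}{0pt}
\item If $k_u=k_v=1$, the sets are disjoint exactly when the spins differ.
\item If $k_u=1$ and $k_v=2$, the sets are disjoint exactly when the spins are equal.
\end{itemize}
Let $H$ be the multigraph obtained by contracting each component of the edges of the second kind to a single node, keeping the edges of the first kind. It has no loop, because the constraints can be satisfied. The mass of a node is the number of vertices in it. Mark a node if it contains a boundary vertex or a cycle of edges of the second kind.

The colourings under consideration correspond bijectively to the proper 3-colourings of $H$ with prescribed colours on the nodes that contain boundary vertices. A vertex is $\alpha$-split if and only if it has a spin and that spin belongs to $\alpha$. So the $\alpha$-chains correspond to the $\alpha$-coloured components of $H$, and flips correspond to flips. A chain $T$ is a free tree if and only if its image $T'$ is a free tree of $H$, and then $m(T')=|T|$. Hence $L_\alpha=L^H_\alpha$, and the Fourier coefficients agree.

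Let $T$ be a free tree of $\alpha$ and let $i=i(\alpha)$. Exactly $|T|-|T'|$ edges of $T$ were contracted. Each of them has an end $w$ with $k_w=2$, and this end holds $i$ because the colour it lacks is in $\alpha$. Each edge of $\partial_HT'$ leads to a vertex outside $T$ whose only colour in $\Gamma$ is $i$. These edges give distinct pairs counted by $n_i(T)$. Therefore
\[
|T'|+2-|\partial_HT'|\geq|T|+2-n_i(T),
\]
and Lemma~\ref{lem:miz} completes the proof.
\end{proof}

\subsection{The spectral gap}

\begin{lemma}\label{lem:gap}
On a loose instance, every $f$ with mean zero satisfies
$\langle f,Lf\rangle\geq\frac12(q-b\Delta)\|f\|^2$.
\end{lemma}

\begin{proof}
Let $\alpha$ and $\alpha'$ be disjoint pairs. Condition on the positions of all other colours and on the numbers $|\sigma(v)\cap\alpha|$. What remains is a product of two sets, with $L_\alpha$ acting on the first factor and $L_{\alpha'}$ on the second. The two operators are positive semidefinite and commute, so $\langle L_\alpha f,L_{\alpha'}f\rangle\geq0$.

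Two distinct intersecting pairs lie in exactly one triple, and each pair lies in $q-2$ triples. With Lemma~\ref{lem:triple} and~\eqref{eq:parseval}, this gives
\begin{align*}
\|Lf\|^2&\geq\sum_\Gamma\Bigl\|\sum_{\alpha\subset\Gamma}L_\alpha f\Bigr\|^2-(q-3)\sum_\alpha\|L_\alpha f\|^2\\
&\geq\frac12\sum_\alpha\calE_\alpha\Bigl[(q-2)(|T|+2)-\sum_{i\notin\alpha}n_i(T)-2(q-3)\Bigr].
\end{align*}
A free tree $T$ has $|T|-1$ edges, and each end of each edge holds a colour of $\alpha$. Hence
\[
\sum_{i\notin\alpha}n_i(T)=\sum_{u\in T}\sum_{w\sim u}|\sigma(w)\setminus\alpha|\leq b\Delta|T|-2(|T|-1).
\]
The expression in square brackets is therefore at least $(q-b\Delta)|T|$. By~\eqref{eq:parseval},
\[
\|Lf\|^2\geq\tfrac12(q-b\Delta)\langle f,Lf\rangle\qquad\text{for all }f.
\]
So every non-zero eigenvalue of $L$ is at least $(q-b\Delta)/2$. A function in the kernel of $L$ is unchanged by flips of free trees. These include all single moves, so the function is constant by Lemma~\ref{lem:connected}.
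\end{proof}

\section{Exponential decay}
\label{sec:decay}

We pass from the spectral gap to decay in space by the standard argument that local updates carry information at bounded speed (see, for example,~\cite{DSVW}). Put $K=2q^2$.

\begin{lemma}\label{lem:cov}
Consider a loose instance. Let $f$ and $g$ depend on the colours of two subsets of $R$ whose distance in $G[R]$ exceeds $2tK$, where $t\geq0$ is an integer. If $g$ has mean zero, then
\[
|\langle f,g\rangle|\leq(1-1/K)^{t/2}\|f\|\,\|g\|.
\]
\end{lemma}

\begin{proof}
Let $P_\alpha$ be the Markov operator that flips each free tree of $\alpha$ with at most $K$ vertices independently with probability $1/2$. It is an orthogonal projection, and it annihilates $\chi_\calF$ exactly when $\calF\neq\emptyset$ and $|T_\calF|\leq K$. For $h$ with mean zero, Lemma~\ref{lem:gap} gives
\[
\frac12\|h\|^2\leq\langle h,Lh\rangle\leq\sum_\alpha\langle h,(I-P_\alpha)h\rangle+\binom q2\frac{\|h\|^2}{K}.
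\]
The last term is at most $\|h\|^2/4$. So, for a uniformly random pair $\alpha$,
\begin{equation}\label{eq:contract}
\E_\alpha\|P_\alpha h\|^2\leq(1-1/K)\|h\|^2 .
\end{equation}

Draw $\sigma_0$ from $\pi$ and apply $t$ such updates with independent random pairs $\alpha_1,\dots,\alpha_t$, obtaining $\sigma_t$. In each update, use a separate coin for every subset of $R$ that could be flipped. Whether a vertex lies in a free tree with at most $K$ vertices can be decided within distance $K$ of it in $G[R]$. Thus, given $\sigma_0$ and the pairs, $\sigma_t(v)$ depends only on the coins of sets contained in the ball of radius $tK$ around $v$. It follows that $f(\sigma_t)$ and $g(\sigma_t)$ are conditionally independent.

Write $P=P_{\alpha_1}\cdots P_{\alpha_t}$. Since $\sigma_t$ has distribution $\pi$,
\[
|\langle f,g\rangle|=|\E\langle Pf,Pg\rangle|\leq\|f\|\bigl(\E\|Pg\|^2\bigr)^{1/2}.
\]
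Now apply~\eqref{eq:contract} $t$ times.
\end{proof}

\restate{thm:ssm}{\thmssm}

\begin{proof}
Let $\calB_0$ be $\calB$ with the empty set at $w$. By the triangle inequality it suffices to compare $\pi_\calB$ with $\pi=\pi_{\calB_0}$. Let $d=d_R(w,R')$. By increasing $C$ we may assume that $d\geq2b$.

Both distributions are products over the components of $G[R]$. Components that miss $R'$ are irrelevant, and components not adjacent to $w$ have the same distribution in both cases. We may therefore assume that every component meets $R'$ and is adjacent to $w$. The instance with boundary colouring $\calB_0$ is then loose.

Let $E$ be the event that no neighbour of $w$ in $R$ holds a colour of $\calB(w)$. On $R$ we have $\pi_\calB=\pi(\cdot\mid E)$. For each neighbour of $w$ in $R$, fix a shortest path from it to $R'$ in $G[R]$, and keep its first $2b$ vertices. These form an induced path. Starting from any colouring, recolour these paths one after another by Lemma~\ref{lem:path}, with $\calB(w)$ placed on $w$. The result lies in $E$, and only a fixed set of at most $2b\Delta$ vertices has been altered. Hence $\pi(E)\geq M^{-2b\Delta}$.

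Let $A$ be an event determined by the colours of $R'$. Apply Lemma~\ref{lem:cov} with $f=1_A$, $g=1_E-\pi(E)$ and $t=\lfloor(d-2)/(2K)\rfloor$. We obtain
\[
|\pi(A\mid E)-\pi(A)|\leq M^{2b\Delta}(1-1/K)^{t/2}.
\]
This proves strong spatial mixing, even without the factor $|R'|$.

The triangular lattice has $\Delta=6$, so it remains to consider $3b\leq q\leq6b$. Fix disjoint $b$-sets $S$ and $S'$, and write the other $q-2b$ colours as a union of four $b$-sets $S_1,\dots,S_4$. Let $R=\{v_1,\dots,v_n\}$, where $v_0,\dots,v_{n+1}$ are consecutive vertices on a lattice line. Colour the adjacent line on one side alternately with $S_1$ and $S_2$, and on the other side alternately with $S_3$ and $S_4$. Give $v_{n+1}$ the empty set.

Every vertex of $R$ is now confined to $S\cup S'$. Placing $S$ or $S'$ on $v_0$ forces the two opposite alternating colourings. The total variation distance at $v_n$ is $1$ for every $n$.
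\end{proof}

A \emph{Gibbs distribution} on an infinite graph is a distribution on its $b$-fold $q$-colourings under which the colouring of each region, given the rest, is uniform.

\begin{corollary}\label{cor:unique}
If $q>b\Delta$, then a connected infinite graph with maximum degree at most $\Delta$ and subexponential growth has at most one Gibbs distribution.
\end{corollary}

\begin{proof}
Fix a finite set $R'$, and let $R$ be a ball of large radius $r$ around one of its vertices. Starting from a feasible boundary colouring, replace its sets by the empty set one at a time. Feasibility is preserved. By Theorem~\ref{thm:ssm}, the marginal on $R'$ changes in total by $O(|\partial R|e^{-cr})$, which tends to zero. So all Gibbs distributions have the same marginal on $R'$.
\end{proof}

\section{Rapidly mixing Kempe dynamics}
\label{sec:mixing}

\restate{thm:mix}{\thmmix}

\begin{proof}
Let $Q_\alpha$ be the step of the Kempe dynamics that uses the pair $\alpha$. It is an orthogonal projection, and it annihilates $\chi_\calF$ for every non-empty set $\calF$ of free trees. Hence
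\[
\langle f,(I-Q_\alpha)f\rangle\geq\E\sum_{\calF\neq\emptyset}\hat f_\alpha(\calF)^2\geq\langle f,L_\alpha f\rangle .
\]
The transition matrix is the average of the $Q_\alpha$, so it is symmetric and positive semidefinite. By Lemma~\ref{lem:gap}, its spectral gap is at least $\gamma=(q-b\Delta)/q^2$. After $t$ steps the total variation distance is at most $|\Omega|e^{-\gamma t}$, and $|\Omega|\leq q^{bn}$.
\end{proof}

\restate{thm:fpras}{\thmfpras}

\begin{proof}
First consider a loose instance. Lemma~\ref{lem:connected} supplies a starting colouring, and Theorem~\ref{thm:mix} supplies a sampler. Reduce the instance at a loose vertex $v$, and let $\Omega'$ be the new set of colourings. For $\sigma\in\Omega'$, let $a(\sigma)\in[1,q]$ be the number of colours held by neither $v$ nor its neighbours. Then
\[
b_v|\Omega|=\sum_{\sigma\in\Omega'}a(\sigma).
\]
The reduced instance is loose, so $|\Omega|/|\Omega'|$ can be estimated to any inverse-polynomial relative error by sampling. At most $b|R|$ reductions lead to the empty instance. Multiplying the estimates gives an FPRAS, as in~\cite{JVV}.

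For an arbitrary full instance, treat the components of $G[R]$ separately. A component with no induced path on $2b$ vertices has at most $\Delta^{2b}$ vertices, and we handle it by enumeration.

Otherwise, choose such a path and let $v$ be its first vertex. Remove $v$ from the region and give it the empty set. This leaves a loose instance, whose set of colourings we again call $\Omega'$. By Lemma~\ref{lem:path}, every member of $\Omega'$ becomes a member of $\Omega$ after recolouring the path. So $|\Omega|\geq M^{-2b}|\Omega'|$.

Let $X(\sigma)\in[0,M]$ be the number of ways to extend $\sigma\in\Omega'$ to $v$. Its mean is $|\Omega|/|\Omega'|\geq M^{-2b}$, so this ratio can also be estimated by sampling. To sample from $\Omega$, draw a colouring from $\Omega'$ and a uniform $b$-set for $v$, and repeat until they are compatible. With exact samples, each attempt succeeds with probability at least $M^{-2b-1}$ and the output is uniform. Using almost uniform samples and $O(\log(|R|/\delta))$ attempts for each component gives total error at most $\delta$.
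\end{proof}

\section{Hardness}
\label{sec:hard}

We now assume that $2b<q<b\Delta$. Equivalently,
\[
\frac1{\Delta-1}<\theta<1,\qquad\text{where }\theta=\frac b{q-b}.
\]
In this section a colouring is a $b$-fold $q$-colouring of a finite graph. For a $b$-set $S$, let $x_S=1_S-(b/q)\mathbf 1\in\mathbb R^q$.

Let $P$ be the transition matrix that moves from a $b$-set to a uniformly random disjoint $b$-set. Its eigenvalues are
\[
(-1)^j\prod_{i=0}^{j-1}\frac{b-i}{q-b-i},\qquad j=0,\dots,b.
\]
The eigenspace for $j=0$ consists of the constants, and that for $j=1$ of the functions $S\mapsto y\cdot x_S$ (see~\cite{Lov}). The eigenvalue for $j=1$ is $-\theta$, and those for $j\geq2$ have modulus at most $\theta^2$. For uniform $S$, the covariance of $x_S$ is a multiple of the identity on the vectors with sum zero. Hence, for a constant $c_1>0$,
\begin{equation}\label{eq:kernel}
D_\ell(S,U):=MP^\ell(S,U)-1=c_1(-\theta)^\ell\,x_S\cdot x_U+O(\theta^{2\ell}).
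\end{equation}

\subsection{A gadget that is cheap to bias}

A \emph{gadget} is a bipartite graph with some dangling half-edges, called \emph{ports}, such that each vertex has at most $\Delta$ edges and ports in total. In a colouring, a port carries the $b$-set of its vertex. Let $\phi\in\mathbb R^q$ be the average of $x_S$ over the sets $S$ carried by the ports.

\begin{lemma}\label{lem:gadget}
There is $\epsilon_0>0$ with the following property. For every $\delta>0$ there is a gadget, with $k\geq1$ ports say, in which a uniformly random colouring satisfies $\phi(1)\geq\epsilon_0$ with probability at least $e^{-\delta k}$.
\end{lemma}

\begin{proof}
Fix a rational $\eta\in(0,1)$ with $(1-\eta)\theta>1/(\Delta-1)$. Take $N$ vertices on each of two sides, each with $\Delta$ half-edges. Order the half-edges on each side independently and uniformly at random. For $j\leq(1-\eta)\Delta N$, join the $j$th half-edge on the left to the $j$th on the right, and merge parallel edges. The remaining $k=\eta\Delta N$ half-edges on the left are the ports.

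\medskip\noindent\emph{The first moment.}
The \emph{type} of a colouring is the triple $(\xi,\lambda,\lambda')$. Here $\xi$ is the empirical distribution of the pairs of sets on joined half-edges, which is supported on disjoint pairs. The distributions $\lambda$ and $\lambda'$ are those of the sets on the unjoined half-edges of the two sides. If $\xi_1,\xi_2$ are the marginals of $\xi$, then the vertices of the two sides have empirical distributions
\[
\mu=(1-\eta)\xi_1+\eta\lambda,\qquad\mu'=(1-\eta)\xi_2+\eta\lambda'.
\]
Let $\mathrm H$ denote entropy. Up to factors polynomial in $N$, there are $e^{N\mathrm H(\mu)}$ assignments to the left side with distribution $\mu$. For each of them, the sequence of sets on the ordered half-edges is uniform among $e^{\Delta N\mathrm H(\mu)}$ possibilities. The same holds on the right. So, for a type whose half-edge and vertex counts are integers, the expected number of colourings is $\exp(\Delta N\Psi+O(\log N))$, where
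\[
\Psi=(1-\eta)\mathrm H(\xi)+\eta\mathrm H(\lambda)+\eta\mathrm H(\lambda')-\frac{\mathrm H(\mu)+\mathrm H(\mu')}{p},
\qquad p=\frac\Delta{\Delta-1}.
\]

For non-negative functions $f,g$ on $b$-sets with $\sum f^p=\sum g^p=1$, consider
\[
(1-\eta)\sum_{S,U}\xi(S,U)\log\frac{f(S)g(U)}{\xi(S,U)}
+\eta\sum_S\lambda(S)\log\frac{f(S)}{\lambda(S)}
+\eta\sum_U\lambda'(U)\log\frac{g(U)}{\lambda'(U)} .
\]
Since relative entropy is non-negative, the maximum of this expression over $(f,g)$ is $\Psi$, attained at $f^p=\mu$ and $g^p=\mu'$. For the same reason, its maximum over all triples of distributions $(\xi,\lambda,\lambda')$ is
\[
F(f,g)=(1-\eta)\log\sum_{S\cap U=\emptyset}f(S)g(U)+\eta\log\sum_Sf(S)+\eta\log\sum_Ug(U),
\]
attained with $\lambda$ proportional to $f$. Thus $\max\Psi=\max F$. Moreover, for every maximiser $(f,g)$ of $F$, some maximiser of $\Psi$ has $\lambda$ proportional to $f$.

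\medskip\noindent\emph{A biased maximiser.}
The pair of constant functions does not maximise $F$. To see this, let $h(S)=x_S(1)$, and take $f$ and $g$ proportional to $1+sh$ and $1-sh$. Since $Ph=-\theta h$ and $p-1=1/(\Delta-1)$, the value of $F$ changes by
\[
\Bigl((1-\eta)\theta-\frac1{\Delta-1}\Bigr)s^2\,\E_S[h(S)^2]+O(s^3),
\]
which is positive for small $s>0$.

Let $(f,g)$ be a maximiser. By symmetry we may assume that $f$ is not constant. Then there are two colours $a,a'$ and a $(b-1)$-set $A$ avoiding them such that $f(A+a)\neq f(A+a')$, where $A+a$ means $A\cup\{a\}$. For every $(b-1)$-set $A$ avoiding $a$ and $a'$, interchange values where necessary so that
\[
f(A+a)\geq f(A+a'),\qquad g(A+a)\leq g(A+a').
\]
This does not change $\sum f$, $\sum g$, $\sum f^p$ or $\sum g^p$. In the sum over disjoint $S$ and $U$, the terms in which each set contains exactly one of $a,a'$ group as
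\[
f(A+a)\,g(B+a')+f(A+a')\,g(B+a).
\]
No such group decreases, by the rearrangement inequality. The total of the other terms is unchanged. So the new pair is also a maximiser.

Under $\lambda=f/\sum f$, the colour $a$ is now strictly more likely than $a'$. Hence some colour has probability $b/q+2\epsilon_0$, with $\epsilon_0>0$. We may rename it as colour~$1$.

\medskip\noindent\emph{Choosing the gadget.}
Let $Z$ be the number of colourings of the random gadget, and let $Z_1$ count those with $\phi(1)\geq\epsilon_0$. There are polynomially many types, so $\E Z\leq\exp(\Delta N\max\Psi+O(\log N))$. Approximate the biased maximiser by a rational type with $\phi(1)\geq\epsilon_0$ and $\Psi\geq\max\Psi-\delta\eta/2$. For a sufficiently large and divisible $N$, this gives $\E Z_1\geq e^{-\delta k}\,\E Z$. Some outcome therefore has $Z_1\geq e^{-\delta k}Z$. Finally, $Z>0$ because the gadget is bipartite and $q\geq2b$.
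\end{proof}

\begin{corollary}\label{cor:phases}
Let $\pi$ be the uniform distribution on the colourings of a gadget from Lemma~\ref{lem:gadget}. There are distributions $\nu_{+1},\nu_{-1}\leq e^{\delta k}\pi$ and a vector $\psi$ such that $\phi$ has mean $\pm\psi$ under $\nu_{\pm1}$, and $\sum_a\psi(a)^3\geq\epsilon_1$, where $\epsilon_1=\epsilon_0^3/q^4$.
\end{corollary}

\begin{proof}
Let $\pi_a$ be $\pi$ conditioned on $\phi(a)\geq\epsilon_0$. By symmetry between the colours, $\pi_a\leq e^{\delta k}\pi$, and the mean of $\phi$ under $\pi_a$ is $\beta(1_{\{a\}}-\mathbf 1/q)$ for some $\beta\geq\epsilon_0$ independent of $a$. Under $\pi$ the mean is zero. Take
\[
\nu_{+1}=\frac{\pi_1+(q-2)\pi}{q-1},\qquad
\nu_{-1}=\frac1{q-1}\sum_{a\neq1}\pi_a,\qquad
\psi=\frac\beta{q-1}\Bigl(1_{\{1\}}-\frac{\mathbf 1}q\Bigr).
\]
Then $\sum_a\psi(a)^3=\beta^3(q-2)/(q^2(q-1)^2)\geq\epsilon_1$.
\end{proof}

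\subsection{Connectors}

Let $\ell$ be a large even integer and put $t=\theta^\ell$. From now on, the constants in $O(\cdot)$ depend only on $q$, $b$ and $\Delta$.

A \emph{connector} is a new vertex joined to three ports by paths of lengths $\ell_1,\ell_2,\ell_3\in\{\ell,\ell+1\}$. If the ports carry $U_1,U_2,U_3$, then the number of ways to colour the new vertices is $\binom{q-b}b^{\ell_1+\ell_2+\ell_3}M^{-2}\,W$, where
\[
W=\E_S\prod_{j=1}^3\bigl(1+D_{\ell_j}(S,U_j)\bigr)
\]
and $S$ is a uniform $b$-set. We call $W$ the \emph{weight} of the connector.

\begin{lemma}\label{lem:connector}
We always have $W=1+O(t^2)$. There is a constant $c_2>0$, independent of $\ell$, and for each $z\in\{-1,1\}$ a distribution on the three lengths, under which
\[
\E W=1+z\,c_2t^3\sum_{a\in[q]}x_{U_1}(a)x_{U_2}(a)x_{U_3}(a)+O(t^4).
\]
\end{lemma}

\begin{proof}
Let $p_j$ be the probability that $S$ contains $j$ given colours. For vectors $y_1,y_2,y_3$ with sum zero, expanding the product gives
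\[
\E_S\prod_{j=1}^3(x_S\cdot y_j)=\kappa\sum_ay_1(a)y_2(a)y_3(a),
\qquad
\kappa=p_1-3p_2+2p_3=\frac{b(q-b)(q-2b)}{q(q-1)(q-2)}>0 .
\]
We have $\E_SD_{\ell_j}(S,U_j)=0$ and $\E_S[D_{\ell_i}(S,U_i)D_{\ell_j}(S,U_j)]=D_{\ell_i+\ell_j}(U_i,U_j)$. Put $s_j=(-\theta)^{\ell_j-\ell}\in\{1,-\theta\}$. By~\eqref{eq:kernel},
\[
W=1+c_1t^2\sum_{i<j}s_is_j\,x_{U_i}\cdot x_{U_j}
+c_1^3\kappa t^3s_1s_2s_3\sum_ax_{U_1}(a)x_{U_2}(a)x_{U_3}(a)+O(t^4).
\]

Let $\rho$ give probability $\theta/(1+\theta)$ to $1$ and $1/(1+\theta)$ to $-\theta$. It has mean $0$ and second moment $\theta$. Choose $(s_1,s_2,s_3)$ with probability
\[
\rho(s_1)\rho(s_2)\rho(s_3)\,(1+z\,s_1s_2s_3).
\]
Then $\E[s_is_j]=0$ for $i\neq j$, and $\E[s_1s_2s_3]=z\theta^3$. The lemma follows with $c_2=c_1^3\kappa\theta^3$.
\end{proof}

\subsection{The reduction}

Consider a system of $m$ equations $y_uy_vy_w=z$, each with three distinct variables and a right-hand side $z\in\{-1,1\}$. Let $\adv(y)$ be the average of $z\,y_uy_vy_w$ over the equations. H{\aa}stad~\cite{Has} proved that, for every $\epsilon>0$, it is $\mathbf{NP}$-hard to distinguish between the following two cases.
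\begin{itemize}
\setlength{\itemsep}{0pt}
\item[(Yes)] Some assignment $y$ with values $\pm1$ has $\adv(y)\geq1-\epsilon$.
\item[(No)] Every assignment $y$ with values $\pm1$ has $\adv(y)\leq\epsilon$.
\end{itemize}
Since $\adv$ is multilinear, the bound in the second case extends to assignments with values in $[-1,1]$.

\restate{thm:hard}{\thmhard}

\begin{proof}
Take $\epsilon=\epsilon_1/(4q)$, which is less than $1/2$. Let $\ell$ be a sufficiently large even constant, and fix a gadget from Lemma~\ref{lem:gadget} with $\delta=t^6$. It has constant size, so it can be built into the reduction. By repeating all equations equally often, we may assume that $m\geq t^{-6}$.

\medskip\noindent\emph{The graph.}
Take one copy of the gadget for every occurrence of a variable, so $3m$ copies in all. The \emph{pool} of a variable consists of the ports of its copies. Draw $r=\lceil t^2km\rceil$ connectors independently, as follows. Choose a uniformly random equation and a uniformly random port from the pool of each of its three variables. Choose the lengths by Lemma~\ref{lem:connector}, with $z$ the right-hand side of the equation. Note that $r\geq t^{-4}$.

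Discard every connector that shares a port with another, and call the resulting graph $G$. It is triangle-free, has maximum degree at most $\Delta$, and has a number of vertices linear in $r$. It has a colouring, because all weights are positive.

Let $W_1,\dots,W_r$ be the weights of all the connectors drawn. Let $Y$ be the mean of $\prod_jW_j$ when the copies of the gadget are coloured uniformly and independently. Let $Y'$ be the same mean with the discarded connectors omitted. The number of colourings of $G$ is $Y'$ times a factor that can be computed in polynomial time.

A given connector uses a given port with probability $1/(km)$. So the expected number of discarded connectors is at most $3r(r-1)/(km)\leq3t^2r$. Since $\log W_j=O(t^2)$, Markov's inequality shows that, with probability at least $0.99$,
\begin{equation}\label{eq:discard}
\log Y'=\log Y+O(t^4r).
\end{equation}

For a fixed colouring of the copies, let $\phi_u$ be the average of $x_S$ over the pool of $u$. Write $\phi_\bullet(a)$ for the assignment $u\mapsto\phi_u(a)\in[-1,1]$. Averaging over the random connector, Lemma~\ref{lem:connector} gives
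\begin{equation}\label{eq:meanW}
\E W_j=1+c_2t^3\sum_{a\in[q]}\adv(\phi_\bullet(a))+O(t^4).
\end{equation}

\medskip\noindent\emph{The No case.}
The connectors are independent, so~\eqref{eq:meanW} gives $\E Y\leq(1+c_2t^3q\epsilon+O(t^4))^r$. By Markov's inequality and $t^4r\geq1$, with probability at least $0.99$,
\begin{equation}\label{eq:no}
\log Y\leq\bigl(\tfrac14c_2\epsilon_1t^3+O(t^4)\bigr)r .
\end{equation}

\medskip\noindent\emph{The Yes case.}
Let $y$ be an assignment with values $\pm1$ and $\adv(y)\geq1/2$. Let $\nu$ colour the copies independently, using the distribution $\nu_{y_u}$ of Corollary~\ref{cor:phases} on each copy belonging to $u$. The density of $\nu$ with respect to the uniform distribution is at most $e^{3m\delta k}\leq e^{3t^4r}$. By Jensen's inequality,
\[
\log Y\geq-3t^4r+\sum_{j=1}^r\E_\nu\log W_j .
\]
As functions of the random connectors, the $r$ summands are independent, identically distributed and of size $O(t^2)$.

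Under $\nu$, the vectors $\phi_u$ are independent with means $y_u\psi$. Also $\log W_j=W_j-1+O(t^4)$. By~\eqref{eq:meanW} and multilinearity, each summand has mean
\[
c_2t^3\,\adv(y)\sum_a\psi(a)^3+O(t^4).
\]
The standard deviation of the sum is $O(t^2\sqrt r)=O(t^4r)$. By Chebyshev's inequality, with probability at least $0.99$,
\begin{equation}\label{eq:yes}
\log Y\geq\bigl(\tfrac12c_2\epsilon_1t^3-O(t^4)\bigr)r .
\end{equation}

\medskip
The implied constants do not depend on $\ell$ or on the gadget. For large enough $\ell$, therefore, \eqref{eq:discard}, \eqref{eq:no} and~\eqref{eq:yes} separate the values of $\log Y'$ in the two cases by at least $c_2\epsilon_1t^3r/8$. This is a fixed positive multiple of $r$, and the number $n$ of vertices of $G$ is linear in $r$. If $c$ is small enough, an approximation within a factor $e^{cn}$ distinguishes the two cases with bounded error. This would give $\mathbf{NP}\subseteq\mathbf{BPP}$, and hence $\mathbf{NP}=\mathbf{RP}$.
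\end{proof}

\end{document}
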